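\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
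\newtheorem{remark}{Remark}[section]

\title{Central Limit Theorems for Planar Ensembles with Arbitrary Weights and Quantization of the Variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the fluctuations of smooth linear statistics for orthogonal polynomial ensembles in the complex plane with respect to arbitrary $n$-dependent measures. Along subsequences, the Laplace transform converges to that of a Gaussian free field on a Borel set, normalized exactly as for the Ginibre ensemble, times a Fredholm determinant associated with a right limit. More generally, for planar ensembles with a recurrence of finite order, the local part of the limiting variance is almost everywhere an integer multiple of the Ginibre variance. Since intermediate values cannot occur, a lower bound of the right order for the variance already implies a Central Limit Theorem. We obtain necessary and sufficient conditions for the Central Limit Theorem in the bulk, and a sufficient condition that involves only the one-point function. As an application, we show that the Gaussian fluctuations of random normal matrices, in the bulk and up to the boundary, require no smoothness of the potential or of the boundary of the droplet.
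\end{abstract}

\section{Introduction}

The eigenvalues of a large random normal matrix fill a compact subset of the plane, called the droplet, and their fluctuations are described by the Gaussian free field. The limit does not depend on the potential, but the existing proofs need the potential to be smooth. In this paper we find all limits of the fluctuations for a class of ensembles on which no regularity is imposed, and we show that the universality of the Gaussian free field comes from an integrality property.

Let $\mu_n$ be a $\sigma$-finite Borel measure on $\bbC$ and let $W_n$ be an $n$-dimensional subspace of $L^2(\mu_n)$, with orthonormal basis $\phi_0,\ldots,\phi_{n-1}$. We consider the probability measure
\begin{equation}\label{eq:ens}
\frac1{n!}\left|\det\left(\phi_{j-1}(z_i)\right)_{i,j=1}^n\right|^2\dd\mu_n(z_1)\cdots\dd\mu_n(z_n)
\end{equation}
on $\bbC^n$. This is a determinantal point process with kernel $K_n(z,w)=\sum_j\phi_j(z)\overline{\phi_j(w)}$ and intensity measure $\rho_n=K_n(z,z)\mu_n$. The main example is the \emph{orthogonal polynomial ensemble}, for which $W_n$ is the space $\cP_n$ of polynomials of degree less than $n$. In that case \eqref{eq:ens} is the two-dimensional Coulomb gas at $\beta=2$,
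$$
\frac1{Z_n}\prod_{i<j}|z_i-z_j|^2\prod_{i}\dd\mu_n(z_i).
$$
The choice $\mu_n=e^{-nQ}\dd A$, with $\dd A$ the area measure, gives the eigenvalues of the random normal matrix model with potential $Q$. For $Q(z)=|z|^2$ we get the Ginibre ensemble.

We study the linear statistics $X_f^{(n)}=\sum_jf(z_j)$. For the Ginibre ensemble, Rider and Vir\'ag \cite{RV} proved that
\begin{equation}\label{eq:GFF}
X_f^{(n)}-\EE X_f^{(n)}\to N\left(0,\frac1{4\pi}\int_\bbC|\nabla f^S|^2\dd A\right)
\end{equation}
in distribution. Here $S$ is the droplet, and $f^S$ is the bounded continuous function that equals $f$ on $S$ and is harmonic outside $S$. Ameur, Hedenmalm and Makarov extended this to real-analytic $Q$, first for $f$ supported in the bulk \cite{AHM1} and then for general $f$ when $S$ is connected and has a smooth boundary \cite{AHM2}. Berman \cite{Ber} proved the bulk result for $Q\in C^{1,1}$ and Lipschitz $f$ supported where $\Delta Q$ is continuous and positive. All $\beta>0$ are treated in \cite{BBNY,LS}, for potentials with several derivatives. Haimi and Romero \cite{HR} consider general reproducing kernels that satisfy pointwise decay estimates. If the droplet is disconnected, or if particles can escape from it, then non-Gaussian terms appear \cite{ACC,AC}. These works all rely on a description of the ensemble at the scale of the distance between particles.

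On the real line there is a theory that needs no such description. Breuer and Duits \cite{BD} showed that the fluctuations of a biorthogonal ensemble with a recurrence are governed by the right limits of the recurrence matrix. This gave Johansson's Central Limit Theorem \cite{J} for a large class of rough measures, and a determinantal formula for the limit in general. Their argument rests on the recurrence matrix being banded. In the plane the matrix is only Hessenberg, and the right limit does not determine the answer: for the Ginibre ensemble it accounts for the part of the integral in \eqref{eq:GFF} over $\bbC\setminus S$ and misses the part over $S$.

Our main result identifies the missing part for every sequence of ensembles with a recurrence. It is always Gaussian, and its variance is
$$
\frac1{4\pi}\int_\bbC g\,|\nabla f|^2\dd A,
$$
where the function $g$ takes only \emph{integer} values. For orthogonal polynomial ensembles $g$ is the indicator function of a set, and the right limit makes no contribution in the interior of that set. In physical terms, at almost every point the $\beta=2$ gas either screens perfectly or not at all. To prove \eqref{eq:GFF} in the bulk it is therefore enough to show that $g\neq0$, and a crude estimate will do.

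The proof starts from a count of dimensions. The map $(p_0,p_1)\mapsto p_0+zp_1$ sends $\cP_n\oplus\cP_n$ onto $\cP_{n+1}$. With the natural norms it is a contraction of rank $n+1$ whose squared Hilbert--Schmidt norm is $n$. Thus its squared singular values fall short of $1$ by amounts that add up to exactly $1$. We apply this observation in every disc and let the radius tend to zero.

Several ideas have precedents. The analogous facts for a single subnormal operator are the Berger--Shaw inequality \cite{BS}, the Helton--Howe trace formula \cite{HH}, and the theorem of Carey and Pincus \cite{CP} that the principal function is integer valued. We use none of these, but they suggested our results. For periodic systems, it is known in physics that invariance of a band under multiplication by $z$ ties its density fluctuations to its Chern number \cite{LVP,OF}. The description of a quadratic form by a derivation into a bimodule comes from the theory of Dirichlet forms \cite{CS}. Deducing a Central Limit Theorem from variance asymptotics for perturbed weights is a standard device, used in \cite{Ber}.

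\section{Statement of results}

We write $\hC$ for the Riemann sphere, $D(a,r)$ for a disc, $|F|$ for the area of a set $F$, and
$$
d(z,w)=\frac{|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}}
$$
for the chordal distance. ``Almost everywhere'' refers to area. The orthogonal projection of $L^2(\mu_n)$ onto $W_n$ is denoted by $P_n$, and bounded functions are identified with multiplication operators.

\subsection{Planar ensembles with a recurrence}

We say that the ensembles \eqref{eq:ens} have a \emph{recurrence of order $k$} if
\begin{equation}\label{eq:rec}
\dim(W_n+zW_n)\le n+k\qquad\text{for all }n.
\end{equation}
Here the dimension is taken in the space of measurable functions modulo $\mu_n$-null functions. Every sequence of orthogonal polynomial ensembles has a recurrence of order $1$.

Without a band structure, right limits are most easily defined using a free ultrafilter $\omega$ on $\bbN$. Recall that $\lim_\omega$ selects one subsequential limit of each bounded sequence, and that the sequence converges if and only if this value does not depend on $\omega$. Let $\mathcal H^R$ be the Hilbert space of bounded sequences $x_n\in L^2(\mu_n)$, with inner product $\lim_\omega\langle x_n,y_n\rangle$, modulo null vectors. A bounded sequence of operators $A_n$ acts termwise and defines an operator $A^R$ on $\mathcal H^R$. In particular, we obtain a projection $P^R$ and a representation $f\mapsto f^R$ of $C(\hC)$. We call these the \emph{right limit} along $\omega$.

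\begin{theorem}\label{th:main}
Consider any sequence of ensembles with a recurrence of order $k$, and fix $\omega$. There are a Borel function
$$
g:\bbC\to\{0,1,\ldots,k\}
$$
and a positive measure $\nu$ on $\{(z,w)\in\hC^2: z\ne w\}$, with $\iint d(z,w)^2\dd\nu\le k$, such that for every real $f\in C^1(\hC)$
\begin{equation}\label{eq:mainvar}
\lim_\omega\Var X_f^{(n)}=\frac1{4\pi}\int_\bbC g|\nabla f|^2\dd A+\frac12\iint(f(z)-f(w))^2\dd\nu(z,w)
\end{equation}
and
\begin{multline}\label{eq:mainlap}
\lim_\omega\EE\left[\exp\left(X_f^{(n)}-\EE X_f^{(n)}\right)\right]\\
=\exp\left(\frac1{8\pi}\int_\bbC g|\nabla f|^2\dd A\right)\det\left(e^{-P^Rf^RP^R}\,P^Re^{f^R}P^R\right).
\end{multline}
The determinant is a Fredholm determinant on the range of $P^R$, and the last term in \eqref{eq:mainvar} equals $\frac12\|[f^R,P^R]\|_2^2$. Both limits are ordinary limits along a subsequence that does not depend on $f$.

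The function $g$ is unchanged if $\mu_n$ is replaced by $v_n\mu_n$, where the $v_n$ are measurable and lie between two positive constants.
\end{theorem}

\begin{remark}
Take an orthogonal polynomial ensemble for a fixed compactly supported measure on $\bbR$, with orthonormal polynomials $p_j$. Then $g=0$. The sequences $(p_{n+j})_n$, $j\in\bbZ$, span a copy of $\ell_2(\bbZ)$ in $\mathcal H^R$. On it, $x^R$ is a right limit of the Jacobi matrix and $P^R$ is the projection onto the negative indices. On its orthogonal complement these two operators commute. So \eqref{eq:mainlap} becomes the general right limit formula of \cite{BD}.
\end{remark}

The determinant can be evaluated for test functions adapted to the set where $g$ is maximal.

\begin{theorem}\label{th:gauss}
In the setting of Theorem \ref{th:main}, let $F\in C^1(\hC)$ be complex valued, with $\db F=0$ almost everywhere on $\{g<k\}$. Put $f=\re F$ and $\sigma_f^2=\frac k{4\pi}\int_\bbC|\nabla f|^2\dd A$. Then $\lim_\omega\Var X_f^{(n)}=\sigma_f^2$, and
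$$
\lim_\omega\EE\left[\exp t\left(X_f^{(n)}-\EE X_f^{(n)}\right)\right]=e^{t^2\sigma_f^2/2},\qquad t\in\bbR.
$$
\end{theorem}

\subsection{Applications to orthogonal polynomial ensembles}

In this subsection $W_n=\cP_n$ and $k=1$. Nothing is assumed about $\mu_n$ except that the ensemble exists.

\subsubsection{Fluctuations in the bulk}

For $a\in\bbC$ and $r>0$, let $\lambda_n(a,r)$ be the largest number $\lambda\ge0$ such that every $p\in\cP_{n+1}$ can be written as $p=p_0+\frac{z-a}rp_1$, with $p_0,p_1\in\cP_n$ and
\begin{equation}\label{eq:division}
\lambda\int\left(|p_0|^2+|p_1|^2\right)\dd\mu_n\le\int\frac{r^2|p|^2}{r^2+|z-a|^2}\dd\mu_n .
\end{equation}
This is a local version of a recurrence coefficient. Indeed, for a compactly supported measure, $r^2\lambda_n(a,r)$ tends to $|\langle zp_{n-1},p_n\rangle|^2$ as $r\to\infty$, where now $p_{n-1}$ and $p_n$ are the orthonormal polynomials.

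\begin{theorem}\label{th:iff}
For an open set $U\subset\bbC$, the following are equivalent.
\begin{enumerate}
\item[(i)] For every real Lipschitz function $f$ with compact support in $U$,
$$
X_f^{(n)}-\EE X_f^{(n)}\to N\left(0,\frac1{4\pi}\int|\nabla f|^2\dd A\right)\quad\text{in distribution.}
$$
\item[(ii)] There is $c>0$ such that $\liminf_n\Var X_f^{(n)}\ge c\int|\nabla f|^2\dd A$ for all real $f\in C_c^\infty(U)$.
\item[(iii)] $\liminf_{r\downarrow0}\liminf_n\lambda_n(a,r)>0$ for almost every $a\in U$.
\item[(iv)] For every $\omega$, we have $g=1$ almost everywhere on $U$.
\end{enumerate}
\end{theorem}

We call $U$ \emph{conducting} if these conditions hold. The next result shows that this can be read off from the one-point function. Let $\rho_n'$ be the density of the absolutely continuous part of $\rho_n$.

\begin{theorem}\label{th:lln}
Let $U$ be open. Let $N_n\to\infty$ be such that $\rho_n(B)=O(N_n)$ for compact $B\subset U$ $($for instance $N_n=n)$. Suppose that
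\begin{equation}\label{eq:lln}
\liminf_{n\to\infty}\int_F\min\left(\rho_n'/N_n,1\right)\dd A>0
\end{equation}
for every Borel set $F\subset U$ of positive area. Then $U$ is conducting.
\end{theorem}

Condition \eqref{eq:lln} holds if $\rho_n'/N_n$ converges, in measure or weakly in $L^1$, to a function that is positive almost everywhere on $U$. In this sense the law of large numbers implies the Central Limit Theorem. Weak convergence of the measures $\rho_n/n$ is not enough; see Example \ref{ex:pinned}.

\subsubsection{Fluctuations up to the boundary}

\begin{theorem}\label{th:boundary}
Let $U$ be a bounded, connected, conducting open set, and put $S=\overline U$. Suppose that $\rho_n(Z)\to0$ for every closed set $Z\subset\bbC$ disjoint from $S$. Then \eqref{eq:GFF} holds for every real, compactly supported Lipschitz function $f$.
\end{theorem}

The boundary of $U$ is arbitrary. It may have cusps, infinitely many components, or positive area.

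\subsubsection{Random normal matrices}

Let $Q:\bbC\to(-\infty,\infty]$ be lower semicontinuous and finite on a set of positive area, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. The equilibrium measure $\sigma$ minimizes
$$
\iint\log\frac1{|z-w|}\dd\sigma(z)\dd\sigma(w)+\int Q\dd\sigma
$$
among probability measures, and its compact support $S$ is the droplet. For a suitable constant $c_Q$, the function $\check Q(z)=2\int\log|z-w|\dd\sigma(w)+c_Q$ satisfies
\begin{equation}\label{eq:frostman}
\check Q\le Q\ \text{ outside a polar set},\qquad \check Q\ge Q\ \text{ on }S;
\end{equation}
see \cite[Theorem I.1.3]{ST}. Let $\sigma'$ be the density of the absolutely continuous part of $\sigma$.

\begin{theorem}\label{th:normal}
Let $\mu_n=v_ne^{-nQ}\dd A$, where $v_n$ and $v$ are measurable and $0\le v\le v_n\le1$. Put $\Sigma=\{\sigma'>0\}\cap\{v>0\}$, and assume $|\Sigma|>0$.
\begin{enumerate}
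\item[(a)] Every open set $U$ with $|U\setminus\Sigma|=0$ is conducting.
\item[(b)] If moreover $U$ is connected, $S=\overline U$, and $Q>\check Q$ outside $S$, then \eqref{eq:GFF} holds for every real, compactly supported Lipschitz function $f$.
\item[(c)] For almost every $a\in\Sigma$ the following holds. If $s_n\to0$, $ns_n^2\to\infty$, and $f$ is real, Lipschitz and compactly supported, then the centered linear statistic of $f((z-a)/s_n)$ converges in distribution to $N(0,\frac1{4\pi}\int|\nabla f|^2\dd A)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Even for $v_n=1$, this removes the smoothness assumptions of \cite{AHM1,AHM2} and of the planar case of \cite{Ber}. Hard walls and singular parts of $\sigma$ are allowed. On the other hand, we always center by the expectation and do not expand it, and our method is restricted to $\beta=2$. For disconnected droplets, Theorems \ref{th:main} and \ref{th:gauss} apply, but we do not evaluate the determinant for general $f$.
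\end{remark}

\subsection{Overview of the rest of the paper}

Section \ref{sec:prel} collects the tools we need. Section \ref{sec:hankel} is the core of the paper. There we split the Hilbert--Schmidt norm of a Hankel operator into the part seen by the right limit and a remainder, and compute the remainder. The theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:ex} contains examples.

\section{Preliminaries}\label{sec:prel}

\subsection{Preliminaries from operator theory}

We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ for the operator, trace and Hilbert--Schmidt norms. The map $(A_n)\mapsto A^R$ is a $*$-homomorphism, and $\|A^R\|\le\lim_\omega\|A_n\|$.

\begin{lemma}\label{lem:ultra}
Let $A=(A_n)$ satisfy $\sup_n\|A_n\|_2<\infty$. List the singular values $s_{j,n}$ of $A_n$ in an order for which $\sup_ns_{j,n}\to0$ as $j\to\infty$, such as the decreasing order. Then $\|A^R\|_2^2=\sum_j(\lim_\omega s_{j,n})^2$. Consequently,
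\begin{equation}\label{eq:diffuse}
\dn A^2:=\lim_\omega\|A_n\|_2^2-\|A^R\|_2^2=\lim_{J\to\infty}\lim_\omega\sum_{j>J}s_{j,n}^2\ge0,
\end{equation}
and $\dn A=0$ if $\sup_n\|A_n\|_1<\infty$.
\end{lemma}

\begin{proof}
Write $A_n=\sum_js_{j,n}\langle\cdot,x_{j,n}\rangle y_{j,n}$ with orthonormal systems. The tails of this sum are small in operator norm, uniformly in $n$. Hence $A^R=\sum_j(\lim_\omega s_{j,n})\langle\cdot,x_j\rangle y_j$, where $x_j=(x_{j,n})_n$ and $y_j=(y_{j,n})_n$ are orthonormal. For the last claim, note that in the decreasing order $\sum_{j>J}s_{j,n}^2\le\|A_n\|_1^2/J$.
\end{proof}

We call $\dn A$ the \emph{diffuse norm} of $A$. It is the seminorm of the positive semidefinite form $\lim_\omega\Tr B_n^*A_n-\Tr (B^R)^*A^R$. By \eqref{eq:diffuse}, multiplying $A$ on either side by a sequence of contractions does not increase it.

\begin{lemma}\label{lem:det}
Let $A$ be bounded and self-adjoint, and let $P$ be an orthogonal projection with $\|[A,P]\|_2<\infty$. Let $P_t$ be the orthogonal projection onto the range of $e^{tA/2}P$. Then, on the range of $P$,
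$$
\det\left(e^{-PAP}Pe^AP\right)=\exp\int_0^1(1-t)\,\|(1-P_t)AP_t\|_2^2\dd t .
$$
\end{lemma}

\begin{proof}
Put $T=PAP$ and $M=M(t)=Pe^{tA}P$. We have
$$
PA^mP-T^m=\sum_{i=1}^{m-1}T^{i-1}PA(1-P)A^{m-i}P,
$$
and the trace norm of this operator is at most $m^2\|A\|^{m-2}\|[A,P]\|_2^2$. So $e^{-tT}M-1$ is an entire function of $t$ with values in the trace class. For real $t$ the operator $M$ is positive and invertible, and $\ell(t)=\log\det(e^{-tT}M)$ satisfies $\ell'=\Tr(M'M^{-1}-T)$. Thus $\ell(0)=\ell'(0)=0$, and
$$
\ell''=\Tr M^{-1/2}\left(M''-M'M^{-1}M'\right)M^{-1/2}=\Tr Y^*A(1-YY^*)AY,
$$
where $Y=e^{tA/2}PM^{-1/2}$. Since $Y$ is an isometry with $YY^*=P_t$, we get $\ell''=\|(1-P_t)AP_t\|_2^2$. Now apply Taylor's formula.
\end{proof}

\subsection{Preliminaries from the theory of determinantal point processes}

For a bounded function $f$, the \emph{Hankel operator} is $H_f=H_f^{(n)}=(1-P_n)fP_n$. Since $P_n$ has finite rank,
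\begin{equation}\label{eq:HS}
\|H_f\|_2^2=\|H_{\bar f}\|_2^2=\frac12\iint|f(z)-f(w)|^2|K_n(z,w)|^2\dd\mu_n(z)\dd\mu_n(w).
\end{equation}
For real $f$ this is the variance of $X_f^{(n)}$.

Changing $\mu_n$ to $v\mu_n$, with $v$ bounded above and below, and keeping $W_n$ fixed, preserves \eqref{eq:rec}. If $\Var_t$ denotes the variance for the measure $e^{tf}\mu_n$, then Taylor's formula gives
\begin{equation}\label{eq:taylor}
\log\EE\left[\exp\left(X_f^{(n)}-\EE X_f^{(n)}\right)\right]=\int_0^1(1-t)\Var_tX_f^{(n)}\dd t .
\end{equation}

\begin{lemma}\label{lem:compare}
If $0<c\le v\le C$, then passing from $\mu_n$ to $v\mu_n$ multiplies $\|H_f\|_2^2$ and $\rho_n$ by factors between $c/C$ and $C/c$.
\end{lemma}

\begin{proof}
The operator $H_f$ can be identified with the map $W_n\to L^2(\mu_n)/W_n$ that sends $h$ to the class of $fh$. The squared norms on both spaces change by factors between $c$ and $C$. For $\rho_n$, use $K_n(z,z)=\sup_{h\in W_n}|h(z)|^2/\|h\|^2$.
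\end{proof}

In particular, if the variances are bounded in $n$, then the integrands in \eqref{eq:taylor} are equicontinuous in $t$, and $\lim_\omega$ may be taken inside the integral.

\subsection{Some results from complex analysis}

We use H\"ormander's estimate in the following form. \emph{Let $\psi$ be subharmonic on $\bbC$, with $\partial\db\psi\ge1_F$ in the sense of measures. Let $\alpha$ vanish outside $F$, with $\int|\alpha|^2e^{-\psi}\dd A<\infty$. Then there is $u$ with $\db u=\alpha$ and}
\begin{equation}\label{eq:hormander}
\int|u|^2e^{-\psi}\dd A\le2\int|\alpha|^2e^{-\psi}\dd A.
\end{equation}
For smooth weights, the bound $\int|\alpha|^2e^{-\psi}/\partial\db\psi$ is classical \cite{Hor}. To deduce \eqref{eq:hormander}, apply it to the mollifications $\psi_\eps\downarrow\psi$, with $\alpha$ restricted to the set where the mollification of $1_F$ is at least $1/2$. Then take a weak limit of the solutions.

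We also use three standard facts from potential theory.
\begin{enumerate}
\item (Beurling's estimate \cite{GM}.) If $L$ is compact and connected, with diameter at least $2R$, then Brownian motion started at $z$ leaves $D(z,R)$ before it hits $L$ with probability at most $C(\dist(z,L)/R)^{1/2}$.
\item (Non-thinness \cite[\S3.8]{Ran}.) If $\phi$ is subharmonic on $\bbC$, $U$ is a domain and $\zeta\in\partial U$, then $\phi(\zeta)=\limsup_{U\ni z\to\zeta}\phi(z)$.
\item (Domination \cite[\S II.3]{ST}, \cite{BT}.) If $\phi$ is subharmonic on $\bbC$, $\phi\le\log(1+|z|^2)+O(1)$, and $\phi\le\check Q$ on the droplet, then $\phi\le\check Q$ everywhere.
\end{enumerate}

\section{Some results for Hankel operators}\label{sec:hankel}

Throughout this section we assume \eqref{eq:rec} and take $n\ge k$.

\subsection{An identity for finite $n$}

For $a\in\bbC$ and $r>0$, put $\zeta=(z-a)/r$ and
$$
\Pi^{a,r}(z)=\frac1{1+|\zeta|^2}\begin{pmatrix}1&\zeta\\ \bar\zeta&|\zeta|^2\end{pmatrix}.
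$$
This is an orthogonal projection of rank one that depends smoothly on $z\in\hC$. We have
\begin{equation}\label{eq:dar}
\frac12\sum_{i,j}\left|\Pi^{a,r}_{ij}(z)-\Pi^{a,r}_{ij}(w)\right|^2=d_{a,r}(z,w)^2:=\frac{r^2|z-w|^2}{(r^2+|z-a|^2)(r^2+|w-a|^2)}.
\end{equation}
In particular $d_{0,1}=d$. An elementary estimate gives
\begin{equation}\label{eq:dlower}
d_{a,r}(z,w)^2\ge\tfrac1{10}\min\left(1,|z-w|^2/r^2\right)\qquad\text{for }|z-a|\le r.
\end{equation}
Let $\bP=P_n\oplus P_n$, and let $\bH^{a,r}=(1-\bP)\Pi^{a,r}\bP$ be the $2\times2$ matrix of the Hankel operators of the entries of $\Pi^{a,r}$. By \eqref{eq:HS} and \eqref{eq:dar},
\begin{equation}\label{eq:energy}
\cE_n(a,r):=\|\bH^{a,r}\|_2^2=\iint d_{a,r}(z,w)^2|K_n(z,w)|^2\dd\mu_n(z)\dd\mu_n(w).
\end{equation}
Finally, put
$$
f_{a,r}(z)=\frac{\bar z-\bar a}{r^2+|z-a|^2},\qquad\kappa_{a,r}(z)=\frac r{r^2+|z-a|^2}.
$$

\begin{lemma}\label{lem:key}
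There are numbers $1\ge t_1\ge\cdots\ge t_{n+k}\ge0$, depending on $n$, $a$ and $r$, with $\sum_jt_j=k$ and the following properties.
\begin{enumerate}
\item[(a)] Apart from zeros, the squared singular values of $\bH^{a,r}$ are the numbers $t_j(1-t_j)$. In particular, $\cE_n(a,r)=k-\sum_jt_j^2\le k$.
\item[(b)] $\|\bH^{a,r}(1-\Pi^{a,r})\|_1\le2k$.
\item[(c)] If $h\in W_n$ and $y\perp W_n$, then
$$
(1-t_1)\,|\langle f_{a,r}h,y\rangle|^2\le\langle\kappa_{a,r}h,h\rangle\langle\kappa_{a,r}y,y\rangle .
$$
\item[(d)] For an orthogonal polynomial ensemble, $\lambda_n(a,r)=1-t_1$ and $\frac12\cE_n(a,r)\le\lambda_n(a,r)\le\cE_n(a,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the superscripts. Define $V:W_n\oplus W_n\to L^2(\mu_n)$ by
$$
V(h_0,h_1)=\frac{h_0+\zeta h_1}{\sqrt{1+|\zeta|^2}}.
$$
Then $M=V^*V$ is the restriction of $\bP\Pi\bP$ to $W_n\oplus W_n$, so $0\le M\le1$. Since $\Pi_{00}+\Pi_{11}=1$, we have $\Tr M=n$. By \eqref{eq:rec}, the rank of $M$ is at most $n+k$. Let $1-t_j$ be its $n+k$ largest eigenvalues. The remaining ones vanish, so $\sum t_j=k$. Part (a) follows from $\bH^*\bH=M-M^2$.

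For (b), insert $\bP+(1-\bP)$ on the right to get
$$
\bH(1-\Pi)=\bH(\bP-M)-\bH\bH^*.
$$
The nonzero singular values of the first term are among the numbers $t_j\sqrt{t_j(1-t_j)}\le t_j$. Hence each term has trace norm at most $k$.

For (c) we may assume $t_1<1$. Then $\sqrt{1-t_1}$ is the smallest nonzero singular value of $V$. So every $h\in W_n+zW_n$ can be written as $h_0+\zeta h_1$ with $h_0,h_1\in W_n$ and
\begin{equation}\label{eq:divW}
(1-t_1)\left(\|h_0\|^2+\|h_1\|^2\right)\le\int\frac{|h|^2}{1+|\zeta|^2}\dd\mu_n=r\langle\kappa_{a,r}h,h\rangle .
\end{equation}
Put
$$
q=h_1-rf_{a,r}h=\frac{h_1-\bar\zeta h_0}{1+|\zeta|^2}.
$$
Then $(1+|\zeta|^2)|q|^2\le|h_0|^2+|h_1|^2$ pointwise. Since $y\perp h_1$, the Cauchy--Schwarz inequality gives
$$
r^2|\langle f_{a,r}h,y\rangle|^2=|\langle q,y\rangle|^2\le\left(\|h_0\|^2+\|h_1\|^2\right)r\langle\kappa_{a,r}y,y\rangle,
$$
and (c) follows from \eqref{eq:divW}.

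The constant in \eqref{eq:divW} is optimal, so $\lambda_n=1-t_1$. (If $\mu_n$ consists of exactly $n$ atoms, both sides vanish.) For $k=1$, the sum $\sum t_j(1-t_j)$ is at least $(1-t_1)\sum t_j=1-t_1$. It is also at most $(1-t_1)+\sum_{j\ge2}t_j=2(1-t_1)$. This proves (d).
\end{proof}

\begin{corollary}\label{cor:bound}
\begin{enumerate}
\item[(a)] If $|f(z)-f(w)|\le L\,d(z,w)$, then $\|H_f\|_2^2\le kL^2/2$. If $f$ is real, then also $\log\EE[\exp(X_f^{(n)}-\EE X_f^{(n)})]\le kL^2/4$.
\item[(b)] If $f$ is real, compactly supported and $|f(z)-f(w)|\le L|z-w|$, then $\Var X_f^{(n)}\le CkL^2|\{f\ne0\}|$, where $C$ is an absolute constant.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from \eqref{eq:HS}, \eqref{eq:taylor} and $\cE_n(0,1)\le k$.

For (b), let $\tau(z)$ be the distance from $z$ to $\{f=0\}$. By symmetry, it suffices to integrate in \eqref{eq:HS} over the pairs with $\tau(w)\le\tau(z)$. For these, $|f(z)-f(w)|\le2L\min(|z-w|,\tau(z))$. Decompose $\{f\ne0\}$ into Whitney squares. On a square with center $a$ and side $r$ we have $\tau\le Cr$. By \eqref{eq:dlower}, the pairs with $z$ in this square contribute at most $CL^2r^2\cE_n(a,r)\le CkL^2r^2$. Now sum over the squares.
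\end{proof}

\subsection{The diffuse norm of a Hankel operator}

Fix $\omega$. By Corollary \ref{cor:bound}, the diffuse norm of the sequence $H_f=(H_f^{(n)})_n$ is defined for all $f\in C^1(\hC)$.

\begin{proposition}\label{prop:diffuse}
There is a Borel function $0\le g\le k$ such that, for all complex valued $f\in C^1(\hC)$,
$$
\dn{H_f}^2=\frac1\pi\int_\bbC g\,|\db f|^2\dd A .
$$
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the Hilbert space obtained from the sequences with bounded Hilbert--Schmidt norm by dividing out the null space of $\dn\cdot$ and completing. Multiplication by $\phi\in C(\hC)$ on the left and on the right defines two commuting $*$-representations $\mathsf L_\phi$ and $\mathsf R_\phi$ on $\mathcal K$. Thus a finite sum $\sum\phi(z)\psi(w)$ acts on $\mathcal K$ as $\sum\mathsf L_\phi\mathsf R_\psi$.

Let $\delta f\in\mathcal K$ be the class of $H_f$. The map $\delta$ is linear, vanishes on constants, and is continuous on $C^1(\hC)$. We write $\Pi=\Pi^{0,1}$ and $\Pi^\perp=1-\Pi$.

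\emph{Step 1: the Leibniz rule.} A direct computation gives
$$
H_{f\phi}=fH_\phi+H_f\phi-H_{\bar f}^*H_\phi-H_fH_{\bar\phi}^*.
$$
The last two terms are bounded in trace norm. By Lemma \ref{lem:ultra}, $\delta(f\phi)=\mathsf L_f\delta\phi+\mathsf R_\phi\delta f$. Since $f\phi=\phi f$, it follows that
\begin{equation}\label{eq:sym}
(\mathsf L_f-\mathsf R_f)\delta\phi=(\mathsf L_\phi-\mathsf R_\phi)\delta f .
\end{equation}

\emph{Step 2: the two actions agree.} By Lemma \ref{lem:key}(b) and Lemma \ref{lem:ultra},
\begin{equation}\label{eq:chiral}
\sum_l\mathsf R_{\Pi^\perp_{lj}}\,\delta\Pi_{il}=0\qquad\text{for all }i,j.
\end{equation}
Apply $\mathsf L_f-\mathsf R_f$ and use \eqref{eq:sym}. We find that $\delta f$ is annihilated by every entry of the matrix function
$$
(\Pi(z)-\Pi(w))\Pi^\perp(w)=\Pi(z)\Pi^\perp(w).
$$
The squared moduli of these entries add up to
$$
\Tr\Pi(z)\Pi^\perp(w)=\frac12\sum_{i,j}|\Pi_{ij}(z)-\Pi_{ij}(w)|^2.
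$$
Hence $\sum_{i,j}\|(\mathsf L_{\Pi_{ij}}-\mathsf R_{\Pi_{ij}})\delta f\|^2=0$. The entries of $\Pi$ generate $C(\hC)$, so $\mathsf L_\phi\delta f=\mathsf R_\phi\delta f$ for all $\phi\in C(\hC)$. From now on we write $\phi\,\delta f$ for this vector.

\emph{Step 3: the chain rule.} In matrix notation, \eqref{eq:chiral} reads $(\delta\Pi)\Pi^\perp=0$. Applying $\delta$ to $\Pi^2=\Pi$ gives $\Pi\,\delta\Pi=(\delta\Pi)\Pi^\perp=0$. Therefore $\delta\Pi=\Pi^\perp(\delta\Pi)\Pi$.

The matrix $\db\Pi$ satisfies the same relations, because the kernel of $\Pi$ is spanned by the holomorphic vector $(-z,1)^T$. Moreover,
$$
|\db\Pi|^2:=\sum_{i,j}|\db\Pi_{ij}|^2=(1+|z|^2)^{-2}\ne0.
$$
At each point, $Y\mapsto\Pi^\perp Y\Pi$ is an orthogonal projection of rank one on the space of $2\times2$ matrices. It is therefore the projection onto $\db\Pi$. This shows that
\begin{equation}\label{eq:chain}
\delta f=\sum_{i,j}\frac{\db f\;\overline{\db\Pi_{ij}}}{|\db\Pi|^2}\,\delta\Pi_{ij}
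\end{equation}
whenever $f$ is an entry of $\Pi$. The coefficients do not depend on the holomorphic coordinate, so they are continuous on $\hC$ for every $f\in C^1(\hC)$. Both sides of \eqref{eq:chain} obey the Leibniz rule and are continuous on $C^1(\hC)$. Since polynomials in the entries of $\Pi$ are dense, \eqref{eq:chain} holds for all $f\in C^1(\hC)$.

\emph{Step 4: the measure.} Take the norm of \eqref{eq:chain} and use the spectral theorem. We obtain a finite positive measure $m$ on $\hC$, independent of $f$, such that
$$
\dn{H_f}^2=\int\frac{|\db f|^2}{|\db\Pi|^2}\dd m .
$$
Sum this over the entries of $\Pi^{a,r}$. With $\theta_{a,r}(z)=(1+|z|^2)\kappa_{a,r}(z)$, Lemma \ref{lem:key}(a) gives
\begin{equation}\label{eq:theta}
\int\theta_{a,r}^2\dd m=\dn{\bH^{a,r}}^2\le k .
\end{equation}
As $\theta_{a,r}(\infty)=r$ is arbitrary, $m$ has no mass at $\infty$. Put $\gamma=\pi(1+|z|^2)^2m$ and
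$$
\psi_r(z)=\frac{r^2}{\pi(r^2+|z|^2)^2}.
$$
Then \eqref{eq:theta} says that $\gamma*\psi_r\le k$. The functions $\psi_r$ form an approximate identity, so $\gamma=g\dd A$ with $0\le g\le k$.
\end{proof}

\subsection{The right limit and the integrality of $g$}

\begin{lemma}\label{lem:jump}
There is a positive measure $\nu$ on $\{z\ne w\}\subset\hC^2$ such that, for all $f\in C^1(\hC)$,
$$
\|H_f^R\|_2^2+\|H_{\bar f}^R\|_2^2=\|[f^R,P^R]\|_2^2=\iint|f(z)-f(w)|^2\dd\nu .
$$
In particular, $\|(\bH^{a,r})^R\|_2^2=\iint d_{a,r}^2\dd\nu\le k$.
\end{lemma}

\begin{proof}
Left and right multiplication give a representation of $C(\hC^2)$ on the Hilbert--Schmidt operators on $\mathcal H^R$. Let $m_f$ be the spectral measure of the vector $C_f=[f^R,P^R]$. From $[\phi^R,C_f]=[f^R,C_\phi]$ we get
$$
|\phi(z)-\phi(w)|^2m_f=|f(z)-f(w)|^2m_\phi.
$$
Sum over $\phi=\Pi_{ij}$. Off the diagonal this gives $m_f=|f(z)-f(w)|^2\nu$, with $\nu=(2d^2)^{-1}\sum m_{\Pi_{ij}}$.

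It remains to show that $m_f$ has no mass on the diagonal. The component $D$ of $C_f$ in the spectral subspace of the diagonal commutes with every $\phi^R$, and so does $D^*$. Multiplying $D$ by spectral projections of $D^*D$, we obtain finite rank operators $D_j$ that also commute with every $\phi^R$ and converge to $D$ in Hilbert--Schmidt norm. Then
$$
\|D\|_2^2=\lim_j\Tr D_j^*[f^R,P^R]=\lim_j\Tr[D_j^*,f^R]P^R=0.
$$
The last assertion follows from \eqref{eq:dar}, since the entries of $\Pi^{a,r}$ are permuted by complex conjugation.
\end{proof}

\begin{proposition}\label{prop:integer}
The function $g$ is integer valued almost everywhere. Moreover, with $g_r=g*\psi_r$,
\begin{equation}\label{eq:lambda}
\lim_\omega\,(1-t_1)\ge g_r(a)-(k-1)\qquad\text{for all $a$ and $r$},
\end{equation}
and
\begin{equation}\label{eq:gformula}
\lim_\omega\cE_n(\cdot,r)\to g\quad\text{in }L^1_{\rm loc}(\bbC)\text{ as }r\downarrow0 .
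\end{equation}
\end{proposition}

\begin{proof}
Fix $a$ and $r$, and let $t_j^R=\lim_\omega t_j$. Since $t_j\le k/j$, Lemmas \ref{lem:ultra} and \ref{lem:key}(a) give
$$
\lim_\omega\cE_n(a,r)=k-\sum_j(t_j^R)^2,\qquad\|(\bH^{a,r})^R\|_2^2=\sum_jt_j^R(1-t_j^R).
$$
The difference of these two quantities is $\dn{\bH^{a,r}}^2=g_r(a)$. Hence
$$
g_r(a)=k-\sum_jt_j^R ,
$$
which implies \eqref{eq:lambda}. Since $\dist(t,\bbZ)\le2t(1-t)$ for $0\le t\le1$, it also implies
\begin{equation}\label{eq:distZ}
\dist(g_r(a),\bbZ)\le2\|(\bH^{a,r})^R\|_2^2=2\iint d_{a,r}^2\dd\nu .
\end{equation}

Let $B$ be a disc. We claim that the integral of the right-hand side over $a\in B$ tends to zero with $r$. Note that
$$
d_{a,r}(z,w)^2=\theta_{a,r}(z)\theta_{a,r}(w)\,d(z,w)^2.
$$
Furthermore, $\int_B\theta_{a,r}(z)^2\dd A(a)\le C_B$ for all $z\in\hC$ and $r\le1$. For $z$ in a bounded set this follows from $\int\kappa_{a,r}(z)^2\dd A(a)=\pi$, and for $z$ far from $B$ the integrand is bounded. By the Cauchy--Schwarz inequality,
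$$
\int_Bd_{a,r}(z,w)^2\dd A(a)\le C_B\,d(z,w)^2.
$$
For fixed $z$ and $w$ the left-hand side tends to zero, because $d_{a,r}\le1$ and $d_{a,r}(z,w)\to0$ for $a\ne z,w$. As $d^2$ is $\nu$-integrable, the claim follows by dominated convergence.

Finally, $g_r\to g$ in $L^1(B)$. So \eqref{eq:distZ} shows that $g$ is integer valued, and \eqref{eq:gformula} follows from $\lim_\omega\cE_n(a,r)=g_r(a)+\iint d_{a,r}^2\dd\nu$.
\end{proof}

\subsection{Hankel operators that vanish in the right limit}

\begin{proposition}\label{prop:vanish}
If $F\in C^1(\hC)$ and $\db F=0$ almost everywhere on $\{g<k\}$, then $H_F^R=0$.
\end{proposition}

\begin{proof}
Let $h$ lie in the range of $P^R$ and $y$ in its kernel. They are represented by sequences $h_n\in W_n$ and $y_n\perp W_n$. Let $m_{h,y}$ be the complex measure on $\hC$ with $\langle\phi^Rh,y\rangle=\int\phi\dd m_{h,y}$, and define $m_{h,h}$ and $m_{y,y}$ in the same way. By Lemma \ref{lem:key}(c) and \eqref{eq:lambda},
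\begin{equation}\label{eq:cauchy}
(g_r(a)-k+1)\left|\int f_{a,r}\dd m_{h,y}\right|^2\le\int\kappa_{a,r}\dd m_{h,h}\int\kappa_{a,r}\dd m_{y,y}.
\end{equation}
For almost every $a$ we have $g_r(a)\to g(a)$, and $|z-a|^{-1}$ is integrable with respect to all three measures. Both $|f_{a,r}|$ and $\kappa_{a,r}$ are bounded by $|z-a|^{-1}$. As $r\downarrow0$, we have $f_{a,r}\to(z-a)^{-1}$ and $\kappa_{a,r}\to0$ for $z\ne a$. So \eqref{eq:cauchy} and dominated convergence give
$$
\int\frac{\dd m_{h,y}(z)}{z-a}=0\qquad\text{for almost every $a$ with }g(a)=k.
$$
Now integrate the Cauchy--Pompeiu formula
$$
F(z)=F(\infty)+\frac1\pi\int\frac{\db F(a)}{z-a}\dd A(a)
$$
against $m_{h,y}$. Fubini's theorem applies because $|\db F(a)|\le C(1+|a|^2)^{-1}$. We obtain $\langle F^Rh,y\rangle=F(\infty)\langle h,y\rangle=0$.
\end{proof}

\section{Proof of Theorems \ref{th:main}--\ref{th:normal}}\label{sec:proofs}

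\begin{proof}[Proof of Theorem \ref{th:main}]
By \eqref{eq:diffuse} and Proposition \ref{prop:diffuse}, for complex valued $f\in C^1(\hC)$,
\begin{equation}\label{eq:split}
\lim_\omega\|H_f\|_2^2=\frac1\pi\int g|\db f|^2\dd A+\|H_f^R\|_2^2 .
\end{equation}
For real $f$ we have $|\db f|^2=\frac14|\nabla f|^2$. So \eqref{eq:mainvar} follows from Lemma \ref{lem:jump}, and $g$ is integer valued by Proposition \ref{prop:integer}.

Next, let $g_t$ be the function associated with $v_n^t\mu_n$, for $0\le t\le1$. By Lemma \ref{lem:compare} and \eqref{eq:gformula}, we have $g_t\le e^{C|t-s|}g_s$ almost everywhere, with $C$ depending only on the bounds for $v_n$. Both functions take values in $\{0,\ldots,k\}$. Hence $g_t=g_s$ as soon as $e^{C|t-s|}<1+1/k$, and so $g_1=g_0$.

To prove \eqref{eq:mainlap}, identify $L^2(e^{tf}\mu_n)$ with $L^2(\mu_n)$ through multiplication by $e^{tf/2}$. The projection onto $W_n$ becomes
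$$
e^{tf/2}P_n(P_ne^{tf}P_n)^{-1}P_ne^{tf/2},
$$
with the inverse taken on $W_n$. Its right limit is given by the same formula, so it is the projection $P_t^R$ onto the range of $e^{tf^R/2}P^R$. Since $g$ is unchanged, \eqref{eq:split} gives
$$
\lim_\omega\Var_tX_f^{(n)}=\frac1{4\pi}\int g|\nabla f|^2\dd A+\|(1-P_t^R)f^RP_t^R\|_2^2 .
$$
Insert this into \eqref{eq:taylor} and apply Lemma \ref{lem:det}.

Finally, the variance and the left-hand side of \eqref{eq:taylor} are convex functions of $f$. By Corollary \ref{cor:bound} they are bounded on bounded subsets of $C^1(\hC)$, uniformly in $n$, and hence equicontinuous. As $C^1(\hC)$ is separable, a diagonal argument produces the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gauss}]
By Proposition \ref{prop:vanish}, $H_F^R=0$, and so $H_f^R=\frac12H^R_{\bar F}$. Apply \eqref{eq:split} to $F$ and to $\bar F$. The left-hand sides are equal by \eqref{eq:HS}. Using also $\int(|\db F|^2-|\partial F|^2)\dd A=0$, we find
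$$
\|H_{\bar F}^R\|_2^2=\frac1\pi\int g\left(|\db F|^2-|\partial F|^2\right)\dd A=\frac1\pi\int(k-g)|\partial F|^2\dd A .
$$
Almost everywhere on $\{g<k\}$ we have $|\partial F|=2|\db f|$. Therefore \eqref{eq:split} gives
$$
\lim_\omega\Var X_f^{(n)}=\frac1\pi\int g|\db f|^2\dd A+\frac1\pi\int(k-g)|\db f|^2\dd A=\sigma_f^2 .
$$
The same holds for the measures $e^{sf}\mu_n$, $s\in\bbR$, since they have the same $g$. Now use \eqref{eq:taylor} with $tf$ in place of $f$.
\end{proof}

The following lemma lets us pass from $C^1$ functions to Lipschitz functions.

\begin{lemma}\label{lem:lip}
Let $O\subset\bbC$ be open. Let $q$ be a nonnegative quadratic form on the real Lipschitz functions with compact support in $O$, such that $q(f)\le\int|\nabla f|^2\dd A$. If $X_f^{(n)}-\EE X_f^{(n)}\to N(0,q(f))$ for all real $f\in C_c^1(O)$, then this holds for all $f$ in the domain of $q$.
\end{lemma}

\begin{proof}
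Let $f$ be Lipschitz and $\eps>0$. By Whitney's approximation theorem \cite[\S6.6]{EG} and a fixed cutoff, there is $f_\eps\in C_c^1(O)$ with $|\{f\ne f_\eps\}|<\eps$ and with Lipschitz constant bounded independently of $\eps$. Then $q(f-f_\eps)=O(\eps)$. By Corollary \ref{cor:bound}(b), also $\sup_n\Var X^{(n)}_{f-f_\eps}=O(\eps)$. Let $n\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:iff}]
(iv)$\Rightarrow$(i). For $f\in C_c^1(U)$, apply Theorem \ref{th:gauss} with $F=f$. The limit does not depend on $\omega$, so the Laplace transforms converge. Lemma \ref{lem:lip} extends the result to Lipschitz functions.

(i)$\Rightarrow$(ii). This is Fatou's lemma.

(ii)$\Rightarrow$(iv). Let $\chi\in C_c^\infty(U)$ be real, and put $f_s=s^{-1}\chi(z)\cos(s\re z)$. As $s\to\infty$, these functions tend to zero and have bounded Lipschitz constants. So the $\nu$-integral in \eqref{eq:mainvar} tends to zero by dominated convergence. By the Riemann--Lebesgue lemma, (ii) yields $\frac1{4\pi}\int g\chi^2\dd A\ge c\int\chi^2\dd A$. Hence $g>0$, and thus $g=1$, almost everywhere on $U$.

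(iv)$\Rightarrow$(iii). By \eqref{eq:lambda} and Lemma \ref{lem:key}(d), we have $\lim_\omega\lambda_n(a,r)\ge(1_U*\psi_r)(a)$ for every $\omega$. So the same bound holds for $\liminf_n\lambda_n(a,r)$, and it tends to $1$ as $r\downarrow0$ when $a\in U$.

(iii)$\Rightarrow$(iv). Since $\cE_n\ge\lambda_n$, formula \eqref{eq:gformula} shows that $g>0$ almost everywhere on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lln}]
Fix $\omega$, a closed disc $B\subset U$, and $\eps>0$. Put $s_n=\eps N_n^{-1/2}$ and
$$
Y_n=\{z\in B:\rho_n(D(z,s_n))\le1/2\}.
$$
By Fubini's theorem and Chebyshev's inequality, $|B\setminus Y_n|\le C\eps^2$ for large $n$, with $C$ independent of $\eps$. Recall that $|K_n(z,w)|^2\le K_n(z,z)K_n(w,w)$ and $\int|K_n(z,w)|^2\dd\mu_n(w)=K_n(z,z)$. Hence
$$
\int_{|w-z|\ge s_n}|K_n(z,w)|^2\dd\mu_n(w)\ge\tfrac12K_n(z,z),\qquad z\in Y_n .
$$
Let $b_n=\min(\rho_n'/N_n,1)$. For $D(a,r)\subset B$ and large $n$, formulas \eqref{eq:dlower} and \eqref{eq:energy} give
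$$
\cE_n(a,r)\ge\frac{s_n^2}{20r^2}\,\rho_n(Y_n\cap D(a,r))\ge\frac{\eps^2}{20r^2}\int_{D(a,r)}1_{Y_n}b_n\dd A .
$$
Let $b$ and $b^\eps$ be the weak-$*$ limits in $L^\infty(B)$, along $\omega$, of $b_n$ and $1_{Y_n}b_n$. Then $b^\eps\le b$ and $\int_B(b-b^\eps)\dd A\le C\eps^2$. By \eqref{eq:lln}, $b>0$ almost everywhere.

Letting $r\downarrow0$ and using \eqref{eq:gformula}, we obtain $g\ge\frac{\pi\eps^2}{20}b^\eps$ almost everywhere on $B$. So $b^\eps$ vanishes on $\{g=0\}$, and $\int_{B\cap\{g=0\}}b\dd A\le C\eps^2$. As $\eps$ is arbitrary, $g=1$ almost everywhere on $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:boundary}]
Let $f\in C_c^1(\bbC)$ be real. We first approximate $f^S$ by functions to which Theorem \ref{th:gauss} applies.

Exhaust $U$ by an increasing sequence of compact connected sets $L_j\subset U$ with smooth boundary. Let $h_j$ equal $f$ on $L_j$ and solve the Dirichlet problem in $\hC\setminus L_j$. Since $\max_{z\in S}\dist(z,L_j)\to0$, Beurling's estimate shows that $h_j\to f$ uniformly on $S$. By the maximum principle, $h_j\to f^S$ uniformly on $\hC$. By Dirichlet's principle, for $l\ge j$,
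$$
\|\nabla h_j\|_{L^2}^2+\|\nabla(h_l-h_j)\|_{L^2}^2=\|\nabla h_l\|_{L^2}^2\le\|\nabla f\|_{L^2}^2.
$$
Hence $\nabla h_j\to\nabla f^S$ in $L^2(\bbC)$, and $\|\nabla f^S\|_{L^2}\le\|\nabla f\|_{L^2}$. This part of the argument applies equally to Lipschitz $f$.

Let $f_j$ be the convolution of $h_j$ with a radial mollifier. We take its support so small that $f_j=h_j$ outside a compact subset of $U$, and that still $f_j\to f^S$ uniformly and $\nabla f_j\to\nabla f^S$ in $L^2$. Because $L_j$ is connected, every component of $\hC\setminus L_j$ is simply connected. So $h_j$ has a harmonic conjugate $\tilde h_j$ on $\hC\setminus L_j$. Put $F_j=f_j+i\chi_j\tilde h_j$, where the smooth real cutoff $\chi_j$ vanishes near $L_j$ and equals $1$ outside a compact subset of $U$. Then $F_j$ is smooth on $\hC$, $\re F_j=f_j$, and $\db F_j$ is supported in $U$.

Fix $\omega$, and write $q(\phi)=\lim_\omega\Var X_\phi^{(n)}$. By Theorem \ref{th:gauss},
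$$
q(f_j)=\frac1{4\pi}\|\nabla f_j\|_{L^2}^2,\qquad\|H^R_{f_j}-H^R_{f_l}\|_2^2\le q(f_j-f_l)=\frac1{4\pi}\|\nabla(f_j-f_l)\|_{L^2}^2 .
$$
So $H^R_{f_j}$ converges in Hilbert--Schmidt norm.

If $\phi\in C(\hC)$ vanishes near $S$, then $\|\phi P_n\|_2^2=\int|\phi|^2\dd\rho_n\to0$. This has two consequences. First, $g=0$ almost everywhere outside $S$, by \eqref{eq:split}. Second, $\|H_\phi^R\|\le\max_S|\phi|$ for every $\phi\in C(\hC)$. The second fact shows that the limit of $H^R_{f_j}$ is $H_f^R$. By \eqref{eq:split} and the first fact,
$$
q(f-f_j)\le\frac1{4\pi}\int_S|\nabla(f-f_j)|^2\dd A+\|H_f^R-H^R_{f_j}\|_2^2\to0,
$$
where we used that $\nabla f=\nabla f^S$ almost everywhere on $S$. We conclude that $q(f)=\frac1{4\pi}\|\nabla f^S\|^2_{L^2}$ for every $\omega$.

By Theorem \ref{th:main} and Lemma \ref{lem:compare}, the hypotheses of the theorem also hold for the measures $e^{tf}\mu_n$. So \eqref{eq:taylor} gives \eqref{eq:GFF} for $f\in C_c^1(\bbC)$, and Lemma \ref{lem:lip} completes the proof.
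\end{proof}

For Theorem \ref{th:normal} we need two lemmas. Put $\Sigma_\eps=\{z\in S:\sigma'(z)\ge\eps,\ v(z)\ge\eps\}$.

\begin{lemma}\label{lem:division}
In the setting of Theorem \ref{th:normal}, suppose that $|\Sigma_\eps\cap D(a,r)|\ge r^2$ and $n\eps r^2\ge2$. Then $\lambda_n(a,r)\ge c\eps$, where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Make an affine change of variable so that $a=0$ and $r=1$, and multiply $\mu_n$ by a constant. Let $F$ and $\Phi$ denote $\Sigma_\eps\cap D(a,r)$ and $n\check Q$ in the new variable. Then $F\subset D(0,1)$, $|F|\ge1$ and $\partial\db\Phi\ge2\pi1_F$. Also $\Phi=2n\log|z|+O(1)$ at infinity. By \eqref{eq:frostman},
$$
\eps1_Fe^{-\Phi}\dd A\le\mu_n\le e^{-\Phi}\dd A .
$$
Put $\varphi=1_F/|F|$ and
$$
\Gamma(z)=\int\frac{\varphi(w)}{z-w}\dd A(w),\qquad\Lambda(z)=2\int\log|z-w|\,\varphi(w)\dd A(w).
$$
Then $\db\Gamma=\partial\db\Lambda=\pi\varphi$. With absolute constants,
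$$
|\Gamma|^2+|1-z\Gamma|^2\le\frac C{1+|z|^2},\qquad\left|\Lambda-\log(1+|z|^2)\right|\le C.
$$
The weight $\psi=\Phi-\Lambda$ satisfies $\partial\db\psi\ge1_F$. Given $p\in\cP_{n+1}$, estimate \eqref{eq:hormander} provides $u$ with $\db u=\pi\varphi p$ and
$$
\int|u|^2(1+|z|^2)e^{-\Phi}\dd A\le C\int_F|p|^2e^{-\Phi}\dd A\le\frac C\eps\int\frac{|p|^2}{1+|z|^2}\dd\mu_n .
$$
The function $u$ is holomorphic near infinity, and the finiteness of the first integral forces $u=O(|z|^{n-3})$ there. Hence the entire functions
$$
p_1=\Gamma p-u,\qquad p_0=p-zp_1=(1-z\Gamma)p+zu
$$
belong to $\cP_n$. The bounds above show that they satisfy \eqref{eq:division} with $\lambda=c\eps$.
\end{proof}

\begin{lemma}\label{lem:outliers}
Let $\mu_n=e^{-nQ}\tilde\mu_n$ with $v\dd A\le\tilde\mu_n\le\tilde\mu$, where $\tilde\mu$ is the area measure or a finite measure. Suppose that $S=\overline U$ for a domain $U$ on which $v>0$ almost everywhere, and that $Q>\check Q$ outside $S$. Then $\rho_n(Z)\to0$ for every closed set $Z$ disjoint from $S$.
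\end{lemma}

\begin{proof}
Let $p_n\in\cP_n$ have norm one, and put $\phi_n=\frac1n\log|p_n|^2$. We claim that
\begin{equation}\label{eq:BW}
\limsup_{n\to\infty}\,\sup_Z\,(\phi_n-\check Q)\le0.
\end{equation}
Let $c_n=\sup(\phi_n-\log(1+|z|^2))$. By the standard compactness theorem for subharmonic functions, every subsequence has a further subsequence along which $c_n\to c\in[-\infty,\infty]$ and $\phi_n-c_n\to\phi$ in $L^1_{\rm loc}$ and almost everywhere. Here $\phi$ is subharmonic and $\phi\le\log(1+|z|^2)$. If $c=-\infty$, there is nothing to prove.

Otherwise, apply Fatou's lemma to $\int e^{n(\phi_n-Q)}v\dd A\le1$. It shows that $\phi+c\le Q\le\check Q$ almost everywhere on $U$, and in particular $c<\infty$. The inequality $\phi+c\le\check Q$ then holds everywhere on $U$, since both sides are subharmonic. It holds on $S$ by non-thinness, and on $\bbC$ by domination. Hartogs' lemma now gives \eqref{eq:BW} for compact $Z$. The maximum principle outside a large disc gives it in general.

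It follows that $K_n(z,z)\le e^{n\check Q(z)+o(n)}$ uniformly on $Z$. By lower semicontinuity and the growth of $Q$, there is $\eta>0$ such that $Q-\check Q\ge\eta\log(2+|z|)$ on $Z$. Therefore $\rho_n(Z)\le e^{o(n)}\int(2+|z|)^{-\eta n}\dd\tilde\mu\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:normal}]
Almost every $a\in\Sigma$ is a density point of $\Sigma_\eps$ for some $\eps>0$. For such $a$ and all small $r$, Lemma \ref{lem:division} gives $\liminf_n\lambda_n(a,r)\ge c\eps$. So condition (iii) of Theorem \ref{th:iff} holds, which proves (a). Part (b) follows from (a), Lemma \ref{lem:outliers} and Theorem \ref{th:boundary}.

For (c), the points $(z_j-a)/s_n$ again form an orthogonal polynomial ensemble. Its constant \eqref{eq:division} at $(b,r)$ is $\lambda_n(a+s_nb,s_nr)$. Since $a$ is a density point and $ns_n^2\to\infty$, Lemma \ref{lem:division} shows that this is at least $c\eps$ for large $n$, for every fixed $b$ and $r$. Hence the whole plane is conducting for the rescaled ensemble.
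\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The Ginibre potential with an arbitrary reference measure}

By the Denisov--Rakhmanov theorem, the Central Limit Theorem of \cite{BD} holds on an interval whenever the weight is positive almost everywhere. Here is a planar counterpart, in which the singular part of the measure is unrestricted.

\begin{theorem}
Let $\mu$ be a finite measure on $\bbC$ whose absolutely continuous part has a density $v$ that is positive almost everywhere in the unit disc. Then the orthogonal polynomial ensembles for $\mu_n=e^{-n|z|^2}\mu$ satisfy \eqref{eq:GFF}, with $S$ the closed unit disc, for every real, compactly supported Lipschitz function $f$.
\end{theorem}

\begin{proof}
For $|a|<1$, let $p(z)=e^{-n|a|^2/2}\sum_{j<n}(n\bar az)^j/j!$. Estimate the omitted terms of the exponential series by the Cauchy--Schwarz inequality and the tail bound for the Poisson distribution. This gives, for some $\eta=\eta(a)>0$,
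$$
\left||p(z)|e^{-n|z|^2/2}-e^{-n|z-a|^2/2}\right|\le e^{-\eta n},\qquad z\in\bbC.
$$
Hence $|p(a)|^2e^{-n|a|^2}\to1$, and by the differentiation theorem for measures, $n\|p\|^2\to\pi v(a)$ for almost every $a$. Since $K_n(a,a)\ge|p(a)|^2/\|p\|^2$, we get $\liminf_n\rho_n'(a)/n\ge1/\pi$ almost everywhere in the disc. By Fatou's lemma and Theorem \ref{th:lln}, the disc is conducting. Lemma \ref{lem:outliers} and Theorem \ref{th:boundary} complete the proof.
\end{proof}

\subsection{Pinned and discrete ensembles}

\begin{example}\label{ex:pinned}
Choose $n$ distinct points, and let $\mu_n$ be the area measure on the union of the discs of radius $r_n$ around them. If $r_n\to0$ fast enough, then each disc contains exactly one particle with overwhelming probability, and $\Var X_f^{(n)}\to0$ for all $f\in C^1(\hC)$. So $g=0$, although $\rho_n/n$ can converge weakly to any probability measure we like.
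\end{example}

\begin{example}
Let $\mu_n$ be any measure on the lattice $s_n\bbZ^2$, with $s_n\to0$. Suppose that the sites $z$ in an open set $U$ are occupied with probabilities $\rho_n(\{z\})\in[\eps,1-\eps]$. The reproducing property gives
$$
\sum_{w\ne z}|K_n(z,w)|^2\mu_n(\{z\})\mu_n(\{w\})=\rho_n(\{z\})\left(1-\rho_n(\{z\})\right).
$$
By \eqref{eq:dlower}, $\liminf_n\cE_n(a,r)\ge\pi\eps(1-\eps)/10$ whenever $D(a,r)\subset U$. So $U$ is conducting. Thus the fluctuations in $U$ are the same at every partial filling of the lattice, whereas at full filling they vanish.
\end{example}

\subsection{Recurrences of higher order}

Let $W_n$ be spanned by the monomials $z^i\bar z^j$ with $0\le i<m$ and $0\le j<k$, so that $n=mk$. These polyanalytic ensembles have a recurrence of order $k$. For the Gaussian weight $e^{-m|z|^2}$, Haimi and Wennman \cite{HW} showed that the limiting variance is $k$ times that of the Ginibre ensemble. In our notation, $g=k$ on the unit disc, so the upper bound in Theorem \ref{th:main} is attained. By Theorems \ref{th:main} and \ref{th:gauss}, their Central Limit Theorem for smooth functions supported in the disc remains true when the Gaussian weight is multiplied by arbitrary measurable functions $v_n$ lying between two positive constants.

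\end{document}
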